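# Noncollapsed limits of Einstein five-manifolds are orbifolds outside a countable set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every noncollapsed Gromov–Hausdorff limit of Einstein 5-manifolds is a smooth Einstein orbifold outside a closed countable set. This settles the codimension-five conjecture in dimension five, as stated by Huang and Ozuch. The main step is to show that two nearby singular points of the same type $\mathbb R\times\mathbb R^4/\Gamma$ are joined by an orbifold geodesic.

## 1. Introduction

A *limit space* $X$ is a pointed Gromov–Hausdorff limit of complete 5-manifolds $(M_i,g_i,p_i)$ with
$$\mathrm{Ric}(g_i)=\Lambda_i g_i,\qquad \Lambda_i\to\Lambda,\qquad \mathrm{Vol}\,B_1(p_i)\ge v>0 .$$
Let $\mathcal S_{\rm orb}$ be the set of points having no neighbourhood isometric to a smooth Einstein orbifold. For a finite group $1\ne\Gamma\subset O(4)$ acting freely on $S^3$, put $\mathcal C_\Gamma=\mathbb R\times\mathbb R^4/\Gamma$, with origin $o$. Let $\mathcal S_\Gamma$ be the set of points whose unique tangent cone is $\mathcal C_\Gamma$.

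### Previous results

In dimension four, noncollapsed Einstein limits are orbifolds [An1, BKN, Ti, CN]. In dimension $n$, the singular set has codimension at least four (Cheeger–Naber [CN]). It is rectifiable, with locally finite $(n-4)$-dimensional measure (Jiang–Naber [JN]). Cheeger, Jiang and Naber [CJN] ask whether it must contain manifold points.

The best results in dimension five are due to Huang and Ozuch [HO]. We use two of them.

* **(HO1)** Outside a countable set, every singular point of a limit space lies in some $\mathcal S_\Gamma$.
* **(HO2)** Let a metric cone be a noncollapsed limit of 5-manifolds with $|\mathrm{Ric}|\to0$. If it is sufficiently close to $\mathcal C_\Gamma$, then it is isometric to $\mathcal C_\Gamma$.

They also prove that a curve contained in $\mathcal S_\Gamma$ is an orbifold geodesic. They deduce that $\mathcal S_{\rm orb}$ is a countable union of points and bi-Lipschitz copies of nowhere dense subsets of $\mathbb R$. This leaves room for Cantor sets, even of positive length. Their "Codimension-5 conjecture in dimension 5" states that $\mathcal S_{\rm orb}$ is countable.

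### New results

**Theorem A.** *For every limit space, $\mathcal S_{\rm orb}$ is closed and countable. Moreover, near any $p\in\mathcal S_\Gamma$, the set $\mathcal S_\Gamma\setminus\{p\}$ consists of orbifold points and is a union of at most two geodesics issuing from $p$.*

In particular, all but countably many singular points are manifold points of the singular set. The bound $\dim\mathcal S_{\rm orb}=0$ is sharp, since conical non-orbifold points occur in limits of Böhm's metrics [Bö].

Theorem A follows from (HO1), (HO2) and the next theorem, whose proof does not use [HO].

**Theorem B.** *For each $\Gamma$ there are $\varepsilon,c>0$ with the following property. Let $p_0,p_1$ be points of a limit space at distance $L>0$, with $|\Lambda|L^2\le\varepsilon$ and*
$$d_{GH}\big(B_s(p_i),B_s(o)\big)\le\varepsilon s\qquad(0<s\le10L,\ i=0,1).\tag{1}$$
*Then $p_0$ and $p_1$ are joined by a geodesic of length at most $2L$ whose interior lies in $\mathcal S_\Gamma$. For each interior point $z$, the ball about $z$ of radius $c\operatorname{dist}(z,\{p_0,p_1\})$ is a smooth Einstein orbifold whose singular points all lie on this geodesic.*

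Distances between balls are pointed throughout. We do not claim that $\mathcal S_{\rm orb}$ is locally finite, and we do not treat dimensions above five.

### Method

Our neck estimate is related to the neck analysis of Buzano and Yudowitz [BY], which builds on [AC]. They extract a bubble at an extremal point and scale. They then use a Kato inequality and an estimate for subsolutions to control an arbitrarily long neck by its two ends. We prove a similar subsolution estimate for a neck around a *segment*. Lemma 2 is the counterpart of their annulus estimate; compare also the Hessian estimate on necks in [JN].

Two further steps are needed. First, the Bianchi identity carries information from $p_0$ and $p_1$ along the segment. It shows that bubbles of size $\lambda$ perturb a smooth orbifold metric only at order $\lambda^4$ (§4). Second, at that order Bochner's formula forces the bubble size to be a convex function along the segment, and this is impossible (§§5–6). No classification or integrability of Ricci-flat ALE spaces is assumed.

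We use standard elliptic theory and these standard facts [An2, Co, CC]:

* Bishop–Gromov comparison, volume convergence, and "volume cone implies metric cone".
* The segment, Poincaré and gradient estimates under a lower Ricci bound.
* The regular set of a limit space is an open Einstein manifold whose completion is $X$.
* Noncollapsed convergence of limit spaces is smooth on the regular set of the limit.

## 2. Theorem B implies Theorem A

Fix $p\in\mathcal S_\Gamma$ and a small $\varepsilon>0$. We claim that there is $r_0>0$ such that every $p'\in\mathcal S_\Gamma$ close enough to $p$ satisfies the inequality in (1) for all $s\le r_0$.

Suppose not. By continuity in the scale, there are $r_j\to0$, points $p_j\in\mathcal S_\Gamma$ with $\operatorname{dist}(p_j,p)=o(r_j)$, and scales $s_j=o(r_j)$ at which equality holds in (1). The volume ratio at $p_j$ is $1/|\Gamma|$ at scale zero and $1/|\Gamma|+o(1)$ at scale $r_j$. So the rescalings by $s_j^{-1}$ subconverge to a cone whose unit ball is at distance exactly $\varepsilon$ from $B_1(o)$. For small $\varepsilon$ this contradicts (HO2).

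Thus Theorem B applies to $p$ and every nearby $p'\in\mathcal S_\Gamma\setminus\{p\}$.

Since the tangent cone at $p$ is $\mathcal C_\Gamma$, the singular points at distance $s$ from $p$ lie within $o(s)$ of two almost antipodal points. Following these two points through the scales divides the singular points near $p$ into two sides. Suppose one side contains a nearby $p'\in\mathcal S_\Gamma$. The geodesic given by Theorem B lies on that side. Any singular point $p''$ on that side is within $o(\operatorname{dist}(p,p''))$ of the geodesic. If $p''$ is close enough to $p$, Theorem B shows that it lies on the geodesic and is an orbifold point.

This proves the second assertion of Theorem A. Hence $\mathcal S_\Gamma\cap\mathcal S_{\rm orb}$ is discrete in itself, and so countable. There are countably many $\Gamma$ up to conjugacy, so (HO1) shows that $\mathcal S_{\rm orb}$ is countable. It is closed by definition. ∎

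## 3. The neck

We now prove Theorem B. Write $\mathcal C=\mathcal C_\Gamma$ and $q=|\Gamma|$. Use coordinates $z=(y,x)\in\mathbb R\times\mathbb R^4$, with Euclidean metric $g_E$. The *axis* is $\{x=0\}$. Since $\Gamma$ fixes no nonzero vector of $\mathbb R^4$,
$$\text{the $x$-components of a smooth $\Gamma$-invariant vector field are }O(|x|).\tag{2}$$

We choose small constants $\sigma,\eta,\delta,\varepsilon$, in this order. Constants $c,C$ depend only on $\Gamma$ and $\sigma$. The symbol $o(1)$ denotes a quantity tending to zero with $\varepsilon$, uniformly in all other data. Metrics or functions are *close at scale $s$* if they are $C^{20}$-close after rescaling by $s^{-1}$.

### 3.1 Charts

Suppose a ball $B_s(z)$ is $\delta s$-close to some ball in $\mathcal C$. By smooth convergence, the approximation can be chosen to be a smooth embedding on the part $\{|x|\ge\eta s\}$ of the half-size ball, with metric $\eta$-close to $g_E$. We call this a *model chart*.

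If two model charts of comparable size overlap in a ball of comparable size centred on the axis, compactness shows that their transition map is $\eta$-close to an isometry of $\mathcal C$. Such isometries have the form $(y,x)\mapsto(\pm y+a,Ox)$. This allows the two patching operations of the usual neck theorem [AC, BY].

* The functions $|x|$ of overlapping charts can be patched by a partition of unity.
* A linearly ordered chain of charts can be joined into one chart. Compose successively with isometries to make the transition maps close to the identity, and interpolate. Each interpolation involves only neighbouring charts, so the local errors do not accumulate.

The charts supplied by (1) have error $o(1)$. The point $p_1$ is singular, so it lies within $o(1)L$ of the axis of the chart at $p_0$ of size $10L$. Join a chain of charts running between the two points and continuing through all dyadic annuli around each of them. Changing $L$ by a factor $1+o(1)$, we obtain an *outer chart* on a neighbourhood of $\Omega/\Gamma$, where
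$$\Omega=\{0<y<L,\ |x|<\sigma d(y)\},\qquad d(y)=y(L-y)/L .$$
At scale $d$ this chart is an $o(1)$-Gromov–Hausdorff approximation. Where $|x|\ge o(1)d$, it is a smooth embedding with metric $o(1)$-close to $g_E$.

Let $\mathcal W\subset X$ be the region enclosed by the image of $\partial\Omega$. The two tips are always omitted from boundaries. On $\mathcal W$, the function $D=\operatorname{dist}(\cdot,\{p_0,p_1\})$ is comparable to $d$.

### 3.2 The bubble scale

For $z\in\mathcal W$ and $0<s\le D(z)$, call $(z,s)$ *good* if $B_s(z)$ is $\delta s$-close to a ball of radius $s$ in $\mathcal C$, with any centre. Let $\ell(z)$ be the supremum of the $s$ for which $(z,s)$ is not good, with $\sup\emptyset=0$. By (1), $\ell\le\theta^2D$ for some $0<\theta=o(1)$. Set
$$m_0=\sup_{\mathcal W}\ \ell/D^{3/4}.$$
Our goal is to prove that $m_0=0$.

Fix any $m>0$ with $m\ge m_0$, and put
$$\lambda=\min\{mD^{3/4},\ \theta D\}\ \ge\ \ell .$$
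All estimates in §§3–4 are uniform in $m$. Lipschitz weights such as $D$ and $\lambda$ are tacitly mollified at the local scale.

**Lemma 1.** *There is a Riemannian manifold with boundary $(M,g)$, with an isometric $\Gamma$-action and an invariant function $r\ge0$, having the following properties. Put $\rho=(r^2+\lambda^2)^{1/2}$.*

1. *$\{r\ge2\lambda\}/\Gamma$ is isometric to a part of $\mathcal W\cup\partial\mathcal W$ containing $\partial\mathcal W$. The rest of $\mathcal W$, called the core, lies within distance $C\lambda$ of this part.*
2. *Near each point, at scale $\rho$, the triple $(M,g,r^2)$ is $C\eta$-close to a piece of $(\mathbb R^5,g_E,|x|^2)$.*
3. *Each point lies on a curve from the fixed set $\{r=0\}$ to $\partial M$ along which $r$ grows at rate at least $1/2$.*

*Proof.* Let $s(z)$ be the largest radius at which the Bishop–Gromov ratio at $z$ is at least $3/4$, or $0$ if there is none. In $\mathcal C$ this radius is comparable to $|x|$, since $1/q\le1/2$.

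At each $z$ take a model chart whose size is a fixed large multiple of $\max\{s(z),\lambda(z)\}$. By volume convergence, either $|x(z)|\le\lambda/4$ in this chart, or $|x(z)|$ is comparable to $s(z)$. Patch the functions $|x|$ to obtain a function $r$, defined down to the level $\lambda/2$. Near $\partial\mathcal W$ use the outer chart.

We have $|\nabla r|=1+O(\eta)$. The gradient flow of $r$ is transverse to both $\Sigma=\{r=\lambda\}$ and $\partial\mathcal W$. It identifies $\{r\ge\lambda\}$ with the product of an interval and $\partial\mathcal W\cong\mathbb R\times S^3/\Gamma$.

Join a chain of model charts along $\Sigma$. This identifies a collar of $\Sigma$ with a region of the form $\{\lambda\le|x|\le2\lambda\}/\Gamma$. Pass to the universal cover of $\{r\ge\lambda\}$ and attach the solid Euclidean tube. On the collar, interpolate between the two metrics and between $r$ and $|x|$. Extend $D$ and $\lambda$ into the tube.

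The statement about the core follows from the model chart at each core point. The other statements follow from the construction. ∎

In particular $|\mathrm{Rm}|\le C\eta\rho^{-2}$ on $M$, and $\mathrm{Ric}=\Lambda g$ where $r\ge2\lambda$. For fixed data, $\inf\lambda/D>0$, so $M$ has bounded geometry at scale $D$. We use this last fact only to see that certain suprema are finite.

### 3.3 Control by the two ends

A *barrier* is a sum of at most two functions $\omega\rho^{-\beta}$, where $\frac12\le\beta\le\frac{19}{10}$, $\omega>0$ and $|\nabla\log\omega|\le1000/D$.

**Lemma 2.** *There is $c_0>0$ such that the following holds. Let $V$ be a barrier, and let $v\ge0$ be locally Lipschitz with $\sup D^5v<\infty$. Suppose that*
$$\Delta v\ge-c_0\rho^{-2}v-\rho^{-2}V\ \text{ weakly on }M,\qquad v\le V\ \text{ on }\partial M .$$
*Then $v\le CV$.*

*Proof.* In flat space, with $\lambda$ constant,
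$$\Delta\rho^{-\beta}=-\beta\rho^{-\beta-4}\big((2-\beta)|x|^2+4\lambda^2\big)\le-\beta(2-\beta)\rho^{-\beta-2}.$$
By Lemma 1(2), passing to $M$ causes a relative error $O(\eta)+o(1)$. The weight $\omega$, mollified at scale $\rho$, causes a relative error $O(\rho/D)=O(\sigma)$, with constant independent of $\sigma$. Hence $\Delta V\le-2c_0\rho^{-2}V$ for every barrier, with a fixed $c_0>0$.

So $\Delta+c_0\rho^{-2}$ has positive strict supersolutions and obeys the maximum principle. Compare $v$ with $CV+tD^{-10}\rho^{-1}$, which dominates $v$ near the tips, and let $t\downarrow0$. ∎

The same barriers solve Dirichlet problems by exhaustion. The proof also applies to $\Omega$ with any metric $o(1)$-close to $g_E$ at scale $d$, using $\rho^2=|x|^2+\sigma^2d^2$.

**Lemma 3.** *There is a $\Gamma$-equivariant harmonic diffeomorphism from $M$ onto $\Omega\cup\partial\Omega$. In these coordinates $\rho\simeq|x|+\lambda$, and*
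$$\rho^l\,|\partial^l(g-g_E)|\le o(1)+C\eta(\lambda/\rho)^{1/2}\qquad(l\le10).\tag{3}$$

*Proof.* Choose an equivariant map $\bar z:M\to\mathbb R^5$ that equals the outer coordinates where $\rho\ge o(1)D$ and satisfies $|\nabla^2\bar z|\le o(1)D\rho^{-2}$. To define it further in, cut off $x$ and mollify the approximate coordinate $y$ at scale $\rho$.

Lemma 2 gives a harmonic map $z$ with the same boundary values and
$$|z-\bar z|\le o(1)\,D\,(D/\rho)^{1/2}.$$
It is equivariant by uniqueness. By Schauder estimates, on $\partial M$ we have $\langle\nabla z^\mu,\nabla z^\nu\rangle=\delta^{\mu\nu}+o(1)$ and $|\nabla^2z|\le o(1)/D$.

Let $N=\sup|\nabla z|<\infty$. Commuting derivatives and using Kato's inequality gives
$$\Delta|\nabla^2z|\ge-C|\mathrm{Rm}||\nabla^2z|-C|\nabla\mathrm{Ric}||\nabla z|
\ge-C\eta\rho^{-2}|\nabla^2z|-C\eta N\lambda^{-3}\mathbf 1_{\{r\le2\lambda\}}.$$
Lemma 2 now yields
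$$|\nabla^2z|\le o(1)D^{-1/2}\rho^{-1/2}+C\eta N\lambda^{1/2}\rho^{-3/2}.$$
Integrate this along the curves of Lemma 1(3). First we get $N\le C+C\eta N$, so $N\le C$. Then we get
$$|\langle\nabla z^\mu,\nabla z^\nu\rangle-\delta^{\mu\nu}|\le o(1)+C\eta(\lambda/\rho)^{1/2}.$$

Thus $z$ is a local diffeomorphism. It maps the interior of $M$ into the convex set $\Omega$, by the maximum principle. It is proper and is bijective on the boundary. Hence it is a covering of degree one. It maps the fixed set onto the axis, which gives $\rho\simeq|x|+\lambda$. The higher derivative bounds follow from Schauder estimates. ∎

From now on we identify $M$ with $\Omega\cup\partial\Omega$.

## 4. A smooth background metric

**Proposition 4.** *There is a smooth $\Gamma$-invariant metric $g_0$ on $\Omega$ that is $o(1)$-close to $g_E$ at scale $d$, with all derivatives in the interior. The tensors $k=g-g_0$ and $Z=\mathrm{Ric}(g_0)-\Lambda g_0$ satisfy:*

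1. *$|\partial^lk|\le C\lambda^4\rho^{-4-l}$ for $l\le5$.*
2. *$|\int\langle k,\Phi\rangle|\le C\lambda^4d$ whenever $\Phi$ is supported in a ball of radius $cd$ and $|\partial^l\Phi|\le d^{-l}$ for $l\le3$. Here $\lambda$ and $d$ are evaluated at the centre of the ball.*
3. *$|Z|\le C\lambda^4d^{-6}$.*

Integrating the first estimate would give the second only with a logarithmic loss, which we cannot afford. In this section, pairings, traces and volumes refer to $g_0$.

### Step 1: construction and a first estimate

Define the Einstein–DeTurck operator by
$$\mathcal E(g)=\mathcal R(g)-\tfrac12\mathcal L_{\xi(g)}g,\qquad \mathcal R(g)=\mathrm{Ric}(g)-\Lambda g,\qquad \xi(g)^\mu=-|g|^{-1/2}\partial_\nu\big(|g|^{1/2}g^{\mu\nu}\big).$$
It has the form $-\frac12g^{\alpha\beta}\partial_\alpha\partial_\beta g+\partial g*\partial g-\Lambda g$. For our metric, $\xi(g)=0$.

Put $\tau=\log(y/(L-y))$. In the metric $d^{-2}g_E$, the domain $\Omega$ is a cylinder of bounded geometry with axial coordinate $\tau$. By Lemma 2 and Schauder estimates, the flat Dirichlet Laplacian is uniformly invertible on scale-invariant Hölder spaces. This remains true with any weight $e^{-50|\tau-\tau_1|}$.

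By (3), the boundary values of $g-g_E$ are $o(1)$, and so is $\Lambda d^2$. The contraction principle gives an invariant solution $g_0$ of
$$\mathcal E(g_0)=0,\qquad g_0=g\ \text{ on }\partial\Omega,$$
which is $o(1)$-close to $g_E$.

The linearization $\mathcal E'$ at $g_0$ and its adjoint are small perturbations of $-\frac12\Delta$. So they are invertible on the same spaces. A local parametrix and the weighted estimate show that the Dirichlet Green kernel of $\mathcal E'$ satisfies
$$|\partial_{z'}^l\mathcal G(z,z')|\le C\min\{|z-z'|,d(z')\}^{-3-l}\,e^{-20|\tau(z)-\tau(z')|}\qquad(l\le3).\tag{4}$$

Subtracting the equations for $g$ and $g_0$ gives, componentwise,
$$|\Delta_gk_{\mu\nu}|\le C\eta\big(\rho^{-1}|\partial k|+\rho^{-2}|k|\big)+C\lambda^{-2}\mathbf 1_{\{r\le2\lambda\}} .$$
Let $N=\sup(|k|+\rho|\partial k|)(\rho/\lambda)^{19/10}$, which is finite. Lemma 2 and gradient estimates give $N\le C(\eta N+1)$, so $N\le C$. With Schauder estimates we obtain, for $\beta=19/10$,
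$$|\partial^lk|\le C\rho^{-l}(\lambda/\rho)^\beta\qquad(l\le5).\tag{5}$$

Put $\xi_0=\xi(g_0)$. Then $Z=\frac12\mathcal L_{\xi_0}g_0$, and the Bianchi identity gives $\Delta_0\xi_0+\mathrm{Ric}_0(\xi_0)=0$. On the boundary, $\xi_0=\xi(g_0)-\xi(g)$ is controlled by $k$. Apply Lemma 2 on $(\Omega,g_0)$. Whenever (5) holds with some $\beta\le4$, we get
$$d|\xi_0|+d^2|\partial\xi_0|+d^2|Z|+d^3|\partial Z|\le C(\lambda/d)^\beta.\tag{6}$$

### Step 2: cancellation in the source

The next lemma says, in effect, that the tube has no mass and no angular momentum. Both are almost conserved along the axis, and both vanish at the tips. The argument is modelled on the derivation of conservation laws for a small body in general relativity.

**Lemma 5.** *Assume (5) with $\beta=19/10$ or $\beta=5/2$. Put $\gamma=\min\{2\beta,4\}$ and $f=\mathcal E'k$. Let $\Phi$ be supported in $B_s(z)$, where $c\lambda(z)\le s\le cd(z)$, with $|\partial^l\Phi|\le s^{-l}$ for $l\le3$. Then*
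$$\Big|\int\langle f,\Phi\rangle\Big|\le Cs^3\big(\lambda(z)/s\big)^\gamma.\tag{7}$$

*Proof.* Rescale so that $d(z)=1$, and write $\lambda_1=\lambda(z)$. Let $T=Z+\mathcal R'k$, where the prime again denotes linearization at $g_0$. Both $f$ and $T$ differ from $\mathcal R(g)$ by quadratic Taylor remainders. Hence
$$|f|+|T|\le C\rho^{-2}(\lambda/\rho)^{2\beta}.\tag{8}$$
This proves (7) if the ball is at distance at least $s$ from the axis. Otherwise, average $\Phi$ over $\Gamma$. We may then assume that it is invariant and supported in a ball of radius $4s$ centred on the axis.

*Reduction to $T$.* By the definition of $\mathcal E$,
$$f=T-\tfrac12\mathcal L_{\xi_0+\xi'k}\,g_0-\tfrac12\mathcal L_{\xi_0}k.$$
Let $n^{\mu\nu}=O(|k|^2)$ be the quadratic Taylor remainder of $|g|^{1/2}g^{\mu\nu}$ at $g_0$. The equation $\xi(g)=0$ reads
$$(\xi_0+\xi'k)^\mu=|g_0|^{-1/2}\partial_\nu n^{\mu\nu}-\tfrac12(\operatorname{tr}k)\,\xi_0^\mu .$$
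Integrating by parts twice bounds the contribution of $n$ by
$$Cs^{-2}\int_{B_{4s}}|k|^2\le Cs^3(\lambda_1/s)^\gamma.$$
By (5) and (6), the terms bilinear in $\xi_0$ and $k$ contribute at most $C\lambda_1^{2\beta}s^{4-\beta}$, which is smaller. It remains to estimate $\int\langle T,\Phi\rangle$.

Put $\bar T=T-\frac12(\operatorname{tr}T)g_0$. After replacing $\Phi$ by $\Phi-\frac13(\operatorname{tr}\Phi)g_0$, we must estimate $\int\langle\bar T,\Phi\rangle$. The Bianchi identity and its linearization give $\operatorname{div}\bar T=k*\nabla Z+\nabla k*Z$. Since $\beta<3$, on each slice we have
$$\int_{\{y=\mathrm{const}\}}|\operatorname{div}\bar T|\,dx\le Cd\,(\lambda/d)^{2\beta}.\tag{9}$$

*A test vector field.* The axis is the fixed set of $\Gamma$, so it is a $g_0$-geodesic. For the rest of the proof, let $(y,x)$ be equivariant Fermi coordinates of $g_0$ along it. In these coordinates $g_0=g_E+O(|x|^2/d^2)$, with the corresponding derivative bounds. Assume that the tip nearest to $z$ is $y=0$.

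By invariance, up to errors $O(|x|^2/s^2)$,
$$\Phi_{00}=\phi(y),\qquad\Phi_{0i}=\psi_{ij}(y)x^j,\qquad\Phi_{ij}=\phi_{ij}(y)+\phi_{ijl}(y)x^l .$$
Define a function $a(y)$ and a skew matrix $\omega(y)$ by
$$2a'=\phi,\qquad\omega_{ij}'=\tfrac12(\psi_{ij}-\psi_{ji}),$$
requiring both to vanish to the right of the support of $\Phi$. Then $|a|\le Cs$ and $|\omega|\le C$. Set
$$\zeta^0=a+\tfrac14(\psi_{ij}+\psi_{ji}-\phi_{ij}')x^ix^j,$$
$$\zeta^i=(\tfrac12\phi_{ij}+\omega_{ij})x^j+\tfrac14(\phi_{ijl}+\phi_{ilj}-\phi_{jli})x^jx^l .$$
Cut off the quadratic terms at $|x|\simeq s$, and cut off all of $\zeta$ at $|x|\simeq\sigma d/4$.

Direct differentiation shows that $\mathcal L_\zeta g_0$ and $\Phi$ agree to first order along the axis. In the slab of length $Cs$ containing the support of $\Phi$, we therefore have
$$|\Phi-\mathcal L_\zeta g_0|\le C\min\{|x|^2/s^2,\ |x|/s\}.$$
By (8), and since $2\beta>3$, the integral of $|T|\,|\Phi-\mathcal L_\zeta g_0|$ over this slab is at most $Cs^3(\lambda_1/s)^\gamma$.

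Between the slab and the tip, $\zeta$ is a cut-off Euclidean Killing field. So $|\mathcal L_\zeta g_0|\le C|x|^2d^{-3}$ there. Also $\lambda\le C\lambda_1d^{3/4}$ there. This region contributes at most
$$C\int\lambda^\gamma d^{1-\gamma}\,dy\le C\lambda_1^\gamma\int_0^Cy^{1-\gamma/4}\,dy\le C\lambda_1^\gamma .$$

Finally, by (9),
$$\Big|\int\langle\bar T,\mathcal L_\zeta g_0\rangle\Big|=2\Big|\int\langle\operatorname{div}\bar T,\zeta\rangle\Big|\le C\lambda_1^{2\beta}\int_0^Cy^{1-\beta/2}\,dy\le C\lambda_1^{2\beta}.$$
There is no boundary term at the tip, because the slice integral of $|T|$ is $O(\lambda^2)$, which tends to zero. Since $\gamma>3$, we have $\lambda_1^{2\beta}\le\lambda_1^\gamma\le s^3(\lambda_1/s)^\gamma$. This proves (7). ∎

### Step 3: proof of Proposition 4

Write $k(z)=\int\mathcal G(z,\cdot)f$, and decompose $\mathcal G(z,\cdot)$ by a partition of unity into three kinds of pieces.

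* On $B_{c\rho(z)}(z)$, use (4) and (8). The contribution is at most $C(\lambda/\rho)^{2\beta}$.
* On dyadic shells of radius $s$ between $c\rho(z)$ and $cd(z)$, use (4) and Lemma 5. Each contributes at most $C(\lambda/s)^\gamma$.
* Cover the rest by balls of radius $cd$, and again use (4) and Lemma 5. The ratio $\lambda/d$ changes by at most a factor $Ce^{|\tau-\tau(z)|/4}$, so these contributions sum to at most $C(\lambda/d)^\gamma(z)$.

Thus (5) improves from the exponent $\beta$ to the exponent $\gamma$; the derivative bounds follow from Schauder estimates. Starting from $19/10$, we obtain $19/5$, and in particular $5/2$. A second application gives the exponent $4$. This proves assertion 1, and (6) gives assertion 3.

For assertion 2, solve the adjoint Dirichlet problem $(\mathcal E')^*\Phi_1=\Phi$. The tensor $\Phi_1$ has size $Cd^2$ in the scale-invariant $C^3$ norm and decays like $e^{-20|\tau-\tau(z)|}$. Since $\int\langle k,\Phi\rangle=\int\langle f,\Phi_1\rangle$, the assertion follows from Lemma 5 with $\gamma=4$, applied on balls of radius $cd$. ∎

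## 5. The equations at order $\lambda^4$

We now show that $m_0=0$ when $\varepsilon$ is small. Suppose not, and take a sequence of counterexamples with $\varepsilon\to0$. We omit the index and pass to subsequences freely.

Take $m=m_0$. Choose a pair $(z_*,s_*)$ that is not good, with $s_*\ge\frac12mD(z_*)^{3/4}$. Rescale so that $D(z_*)=1$, and let $p_0$ be the tip nearest to $z_*$. Then
$$m/2\le s_*\le m,\qquad m\le2\theta^2\to0 .$$
Put $E=m^4$.

The lengths $L$ converge to some $L_\infty\in(0,\infty]$, and the domains converge to a domain $\Omega_\infty$ with axis $I=(0,L_\infty)$. On compact subsets of $\Omega_\infty$ we eventually have $\lambda=mD^{3/4}$. Also $g_0\to g_E$ smoothly there, and $\Lambda\to0$.

We only use compact subsets from now on. By a diagonal argument, we may replace each $X$ by a smooth Einstein manifold approximating it. Take the approximation so close that the blow-up limits at scale $m$ are unchanged, and that the metric outside the core changes by less than $m^{10}$ in $C^{10}$, as does $\Lambda$. Proposition 4 then remains valid on every compact set.

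### 5.1 Comparing integrals

Fix an invariant domain $U\Subset\Omega_\infty$. Constants may now depend on $U$, and we shrink $U$ slightly when using interior estimates.

Choose a cutoff $\chi=\chi(|x|/m)$ that vanishes near the core and equals one outside a tube $\mathcal T=\{|x|\le Cm\}$. Extend $y$ over the core to a uniformly Lipschitz function $\hat y$. Then $\Psi=(\hat y,\chi x)$ is a uniformly Lipschitz map from our region of $X$ to $\Omega/\Gamma$, and it is the identity outside $\mathcal T$.

For an invariant function $v$, write $\hat v=v\circ\Psi$. We also write $U$ and $\mathcal T$ for their preimages in $X$. In both spaces, $\mathcal T\cap U$ is covered by $C/m$ balls of radius $Cm$. So it has volume $O(E)$.

Call a sequence of functions $v$ on $U\setminus\mathcal T\subset\mathbb R^5$ *tame*, with *background* $v_0$, if $v_0$ is bounded in $C^\infty(U)$ and, for some fixed $N$,
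$$|v|\le C,\qquad\int_{U\setminus\mathcal T}|v-v_0|^2\le CE,\qquad\Big|\int_{U\setminus\mathcal T}(v-v_0)\Phi\Big|\le CE\|\Phi\|_{C^N}$$
for all $\Phi\in C_c^\infty(U)$.

By Taylor's formula, a smooth function of $z$ and finitely many tame quantities is tame. By Proposition 4, $g_{\mu\nu}$ is tame. So is $x^i\partial_\alpha g_{\mu\nu}$; for the last condition, integrate by parts on all of $U\subset\mathbb R^5$ and discard the tube.

For a compactly supported integrand $J$, let $[J]$ be its integral on $X$ minus the integral of its background counterpart on $(\Omega,g_0)/\Gamma$. The definitions give the following rule.

**Rule 1.** Suppose $J$ is bounded on $\mathcal T$ and tame outside it. Then $[J]=O(E)$. Suppose in addition that $J=o(1)$ on $\mathcal T$, and that outside $\mathcal T$ it is a sum of tame quantities times functions tending to zero in $C^\infty(U)$. Then $[J]=o(E)$.

We also need a form of Rellich's lemma. It follows from the uniform Poincaré inequality on balls of a fixed, arbitrarily small radius:
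$$\|v\|_{H^1}^2=O(E)\ \text{ and }\ \int v\hat\Phi=O(E)\text{ for every invariant test function }\Phi\quad\Longrightarrow\quad\|v\|_{L^2_{\rm loc}}^2=o(E).\tag{10}$$

**Lemma 6.** *Let $v_0$ be invariant and bounded in $C^\infty_{\rm loc}$. There is a function $v$ on $U\subset X$ such that*
$$\Delta v=\widehat{\Delta_0v_0},\qquad|v|+|\nabla v|\le C,\qquad\|v-\hat v_0\|_{H^1}^2\le CE,$$
*and such that $v$ and $\partial_\mu v$ are tame, with backgrounds $v_0$ and $\partial_\mu v_0$. Any two such functions differ by $o(\sqrt E)$ in $H^2_{\rm loc}$.*

*Proof.* Take a smooth invariant domain $U'$ with $U\Subset U'\Subset\Omega_\infty$. For $\varphi\in H_0^1(U')$ on $X$, put
$$\mathcal F_{v_0}(\varphi)=\int\langle\nabla\hat v_0,\nabla\varphi\rangle+\widehat{\Delta_0v_0}\,\varphi .$$
Compare this with the identity
$$\int\chi\big(\langle\nabla v_0,\nabla\varphi\rangle_0+\varphi\Delta_0v_0\big)\,d\mathrm{vol}_0=-\int\varphi\langle\nabla v_0,\nabla\chi\rangle_0\,d\mathrm{vol}_0 .$$
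By (2), $|\langle\nabla v_0,\nabla\chi\rangle_0|\le C\mathbf 1_{\mathcal T}$. Since $\|k\|_{L^2}^2=O(E)$, we obtain
$$|\mathcal F_{v_0}(\varphi)|\le C\sqrt E\,\|v_0\|_{C^2}\|\varphi\|_{H^1}.\tag{11}$$
Rule 1 also gives $|\mathcal F_{v_0}(\hat\varphi)|\le CE\|\varphi\|_{C^N}$ for smooth, invariant, compactly supported $\varphi$.

Choose an invariant cutoff $\psi\in C_c^\infty(U')$ equal to one near $\overline U$. Define $v_1\in H_0^1(U')$ by
$$\int\langle\nabla v_1,\nabla\varphi\rangle=-\mathcal F_{v_0}(\hat\psi\varphi)\quad\text{for all }\varphi\in H^1_0(U'),$$
and set $v=\hat v_0+v_1$. This function solves the required equation near $U$. The $H^1$ bound follows from (11), and the pointwise bounds follow from gradient estimates.

Given an invariant test function $\Phi$, solve $\Delta_0\varphi=\Phi$ on $U'$ with zero boundary values. Then
$$\int\hat\Phi\,v_1=\mathcal F_\varphi(v_1)+\mathcal F_{v_0}(\hat\psi\hat\varphi)=O(E)\|\Phi\|_{C^N}.$$
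Hence $v$ is tame.

To test $\partial v$, it suffices to use invariant vector fields $Y$. Integrate $\chi Y^\mu\partial_\mu v_1$ by parts. By (2), $Y^\mu\partial_\mu\chi$ is bounded and supported in $\mathcal T$. So $\partial v$ is tame as well.

The difference of two such functions is harmonic, and is $o(\sqrt E)$ in $L^2_{\rm loc}$ by (10). The Caccioppoli and Bochner inequalities give the last assertion. ∎

### 5.2 Three measures on the axis

In the Fermi coordinates of $g_0$, let $u_0$ be the coordinate along the axis, normalized so that $u_0\to y$. Let $w_0$ be half the squared distance to the axis, so that $w_0\to|x|^2/2$. Let $u$ and $w$ be the corresponding functions given by Lemma 6. The function $w$ is an analogue of the one used by Biquard and Hein [BH] to study the renormalized volume of ALE spaces.

Define
$$A=\nabla^2u,\qquad B=\nabla^2w-g+du\otimes du,$$
$$P=|\nabla u|^2-1,\qquad Q=\langle\nabla u,\nabla w\rangle,\qquad R=|\nabla w|^2-2w .$$
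The background quantities $A_0,B_0,P_0,Q_0,R_0,\Delta_0u_0$ and $\Delta_0w_0-4$ all tend to zero smoothly. Moreover, $A_0$ and $B_0$ vanish on the axis. The functions $u-\hat u_0$ and $w-\hat w_0$ tend to zero uniformly, since they are uniformly Lipschitz and tend to zero in $L^2$.

Write $\equiv$ for equality up to terms of the following two types:

* **(a)** terms with a factor $\Lambda$, $\Delta u$ or $\Delta w-4$, or the gradient of one of the last two;
* **(b)** terms containing a product of two of $P,Q,R$.

In both types, the remaining factors involve only $g$, $u$, $w$, $du$ and $dw$.

Bochner's formula gives
$$\begin{aligned}
2|A|^2&\equiv\Delta P,\\
2\langle A,B\rangle&\equiv\Delta Q+\langle\nabla P,\nabla u\rangle,\\
2|B|^2&\equiv\Delta R+4\langle\nabla Q,\nabla u\rangle-2\langle\nabla P,\nabla w\rangle.
\end{aligned}$$
For the second line, use $2A(\nabla u,\nabla u)=\langle\nabla P,\nabla u\rangle$. For the third, use $|g-du\otimes du|^2=4+P^2$ and
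$$\nabla^2w(\nabla u,\nabla u)=\langle\nabla Q,\nabla u\rangle-\tfrac12\langle\nabla P,\nabla w\rangle .$$

Put $\square=\partial_u^2+2w\partial_w^2+4\partial_w$. Multiply the three identities by test functions $F_i(u,w)$ supported in $U$, and integrate by parts. This gives
$$\begin{aligned}
2\int F_1|A|^2&\equiv\int P\,\square F_1,\\
2\int F_2\langle A,B\rangle&\equiv\int Q\,\square F_2-P\,\partial_uF_2,\\
2\int F_3|B|^2&\equiv\int R\,\square F_3-4Q\,\partial_uF_3+P\,(8F_3+4w\,\partial_wF_3).
\end{aligned}\tag{12}$$
The same identities hold on the background, with additional terms from $Z$. By Proposition 4, these are bounded by $CE\int|F_i|$.

Next let $H$ be $A_0$ or $B_0$. Then $H=x^iH_i$ with $H_i\to0$ smoothly. For a test function $F(u,w)$, we have
$$\int F\langle\nabla^2u,\chi H\rangle=-\int\langle\nabla u,\operatorname{div}(F\chi H)\rangle .$$
The right side falls under the second part of Rule 1, because $x^i\partial g$ is tame and $x^i\nabla\chi$ is bounded. The same holds with $w$ in place of $u$. Put $\dot A=A-\chi A_0$ and $\dot B=B-\chi B_0$. Expanding the products gives
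$$\int F|\dot A|^2=\big[F|A|^2\big]+o(E),\tag{13}$$
and likewise for $\langle\dot A,\dot B\rangle$ and $|\dot B|^2$.

All terms on the right of (12), including the omitted ones, fall under Rule 1. Therefore
$$\|\dot A\|_{L^2_{\rm loc}}^2+\|\dot B\|_{L^2_{\rm loc}}^2\le CE.\tag{14}$$

We also have the identities
$$\nabla P=2A(\nabla u),\qquad\nabla Q=A(\nabla w)+B(\nabla u)-P\nabla u,\qquad\nabla R=2B(\nabla w)-2Q\nabla u .$$
With (14), they show that $P-\hat P_0$, $Q-\hat Q_0$ and $R-\hat R_0$ are $O(\sqrt E)$ in $H^1_{\rm loc}$. By (10), they are $o(\sqrt E)$ in $L^2_{\rm loc}$. Expanding a product around $\hat P_0,\hat Q_0,\hat R_0$ and using Rule 1, we obtain a second rule.

**Rule 2.** Every term $J$ of type (a) or (b) satisfies $[J]=o(E)$.

Push forward by $\Psi$ and take weak limits of measures:
$$E^{-1}|\dot A|^2\,d\mathrm{vol}\rightharpoonup e,\qquad E^{-1}\langle\dot A,\dot B\rangle\,d\mathrm{vol}\rightharpoonup b,\qquad E^{-1}|\dot B|^2\,d\mathrm{vol}\rightharpoonup h .$$
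By the last assertion of Lemma 6, these limits do not depend on the choice of $U$, $u$ and $w$. So they are defined on all of $\Omega_\infty/\Gamma$.

Away from the axis, $u-u_0$ and $w-w_0$ are $o(\sqrt E)$ in $L^2$ and have Laplacians $O(E)$. By interior estimates, the three measures are supported on the axis $I$. By construction,
$$\begin{pmatrix}e&b\\ b&h\end{pmatrix}\ge0.\tag{15}$$

Let $I_t\subset I$ be an interval of length comparable to $t$ on which $d\simeq t$. After rescaling by $t^{-1}$, the derivation of (14) applies with uniform constants and with $E/t$ in place of $E$. Scaling back gives
$$e(I_t)\le Ct^2,\qquad h(I_t)\le Ct^4,\tag{16}$$
with $C$ independent of $t$.

### 5.3 Convexity

**Proposition 7.** *As distributions on $I$, we have $h'=-4b$ and $h''=12e$.*

*Proof.* For a test function $F(u,w)$, integrate the divergence of $(2wF_w+4F)\nabla u-F_u\nabla w$. The terms not involving $P,Q,R$ cancel, up to type (a). We obtain
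$$\int(2wF_{uw}+4F_u)P+(2wF_{ww}+6F_w-F_{uu})Q-F_{uw}R\equiv0.\tag{17}$$

Given a test function $\phi(u,w)$, choose
$$\begin{aligned}
F&=\phi_{uu}+2w\phi_{ww}+2\phi_w,&F_1&=3\phi_u+2w\phi_{uw},\\
F_2&=2w\phi_{ww}+4\phi_w-\phi_{uu},&F_3&=-\phi_{uw}.
\end{aligned}$$
Then
$$\begin{aligned}
\square F_1-\partial_uF_2+8F_3+4w\,\partial_wF_3&=2wF_{uw}+4F_u,\\
\square F_2-4\,\partial_uF_3&=2wF_{ww}+6F_w-F_{uu},\\
\square F_3&=-F_{uw}.
\end{aligned}$$
To check these, put $K=2w\partial_w^2+4\partial_w$. The three lines follow, in order, from
$$K(2w\partial_w+3)=(2w\partial_w+5)K,\qquad(K+2\partial_w)(K-2\partial_w)=K^2,\qquad K\partial_w=\partial_w(K-2\partial_w).$$

So the right sides of (12) add up to the left side of (17). Subtract the background identities, apply Rule 2 and (13), and divide by $E$. In the limit,
$$\Big|\int_IF_1\,de+F_2\,db+F_3\,dh\Big|\le C\int_{\mathbb R^5}\big(|F_1|+|F_2|+|F_3|\big)\big(y,\tfrac12|x|^2\big)\,dy\,dx.\tag{18}$$
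The right side comes from $Z$.

Take $\phi=(\phi_0(u)+w\phi_1(u))\,\psi(w/s^2)$, where $\phi_0,\phi_1\in C_c^\infty(I)$ and $\psi$ is a cutoff equal to one near zero. Then $F_i=O(s^{-2})$, with support of volume $O(s^4)$. So the right side of (18) tends to zero with $s$. On the axis,
$$F_1=3\phi_0',\qquad F_2=4\phi_1-\phi_0'',\qquad F_3=-\phi_1' .$$
Hence $4b+h'=0$ and $3e'+b''=0$.

It follows that $12e-h''$ is a constant $a$. Test against a bump function on $I_t$ and use (16). This gives $|a|t\le Ct^2$ for all small $t$, so $a=0$. ∎

**Corollary 8.** $e=0$.

*Proof.* Since $h''=12e\ge0$, the measure $h$ is a nonnegative convex function. By (16), $h\le Cd^3$. If $L_\infty<\infty$, then $h$ tends to zero at both ends of $I$, so $h=0$.

Suppose $L_\infty=\infty$, so that $d=y$. The absolutely continuous part of (15), with Proposition 7, gives
$$hh''\ge\tfrac34(h')^2$$
as measures. Hence $(h+t)^{1/4}$ is convex for every $t>0$, and so is $h^{1/4}$. But $0\le h^{1/4}\le Cy^{3/4}$ on $(0,\infty)$, and a convex function with these bounds vanishes. In both cases $e=h''/12=0$. ∎

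## 6. End of the proof of Theorem B

Since $A_0\to0$, Corollary 8 shows that, for each fixed $K$ and over each compact subinterval of $I$,
$$\int_{\{|\chi x|\le Km\}}\big(|A|+|P|\big)=o(m^4).\tag{19}$$
We deduce that the bubble at $z_*$ must persist along the axis, which will be a contradiction. The use of integral Hessian bounds to transport geometry is in the spirit of [CoN].

**The bubble.** Let $Y$ be a pointed limit of $X$ rescaled by $m^{-1}$ at $z_*$. Since $(z_*,s_*)$ is not good, the point $z_*$ stays within $Cm$ of the core; otherwise its ball would be almost flat. For the same reason, $Y$ is not isometric to $\mathcal C$. By Proposition 4, the tangent cone of $Y$ at infinity is $\mathcal C$. So all volume ratios in $Y$ are at least $1/q$.

Define a smoothed volume ratio on $X$ by
$$\Theta(z)=m^{-5}\int\vartheta\big(\operatorname{dist}(z,z')/m\big)\,dz',\qquad\vartheta(t)=c_5(1-t^2)_+^2,$$
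where $c_5$ is chosen so that $\Theta=1$ on $\mathbb R^5$. These functions converge locally uniformly to the corresponding function on $Y$.

On $Y$ we have $\Theta>1/q$ everywhere. Indeed, equality at a point would make all volume ratios there equal to $1/q$. Then $Y$ would be a cone, and hence equal to its tangent cone at infinity $\mathcal C$.

Put $y_*=\hat y(z_*)$. By Proposition 4, we can fix $K$ so that $\Theta\ge3/4$ where $|\chi x|\ge Km$ and $\hat y\le y_*+m$. The slab $\{|\hat y-y_*|\le m,\ |\chi x|\le Km\}$ lies within $Cm$ of $z_*$. So there is $\kappa\in(0,1/10)$ such that, eventually, $\Theta\ge1/q+2\kappa$ on this slab. Set
$$G=(1/q+2\kappa-\Theta)_+\cdot\mathbf 1_{\{\hat y\le y_*\}} .$$
This function is Lipschitz and is supported in the tube $\{|\chi x|\le Km\}$.

Now choose $y_1>0$ small. Where $y_1\le y\le2y_1$, we have $\lambda\le Cmy_1^{3/4}$. By Proposition 4, the geometry there at scale $m$ is as close to that of $\mathcal C$ as we wish, once $y_1$ is small enough. Hence $G\ge\kappa$ on a subset of $\{y_1\le y\le2y_1\}$ of volume at least $c_1m^4$, where $c_1>0$ is independent of the index.

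**Transport.** Write $\mathsf d=\operatorname{dist}(z,z')$. Integrating by parts in $z'$ gives
$$\langle\nabla u,\nabla\Theta\rangle(z)=m^{-5}\int\Big(m^{-1}\vartheta'(\mathsf d/m)\,\big(\nabla u(z)\cdot\nabla_z\mathsf d+\nabla u(z')\cdot\nabla_{z'}\mathsf d\big)+\vartheta(\mathsf d/m)\,\Delta u(z')\Big)dz'.$$
By the first variation formula, the inner bracket is bounded by the integral of $|A|$ along the minimizing geodesic from $z$ to $z'$. Also $|\Delta u|\le\sqrt5\,|A|$. The segment inequality therefore gives
$$\int_{B_m(z)}|\langle\nabla u,\nabla\Theta\rangle|\le C\int_{B_{10m}(z)}|A| .$$
Cover the tube by such balls with bounded overlap and use (19). Over compact subintervals of $I$, we get
$$\int|\operatorname{div}(G\nabla u)|=o(m^4).$$

Let $\phi$ be the piecewise linear function rising from $0$ at $y_1/2$ to $1$ at $3y_1$, and constant outside this interval. The vector field $\phi(u)G\nabla u$ has compact support. Hence
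$$\int\phi'(u)\,G\,|\nabla u|^2=-\int\phi(u)\operatorname{div}(G\nabla u)=o(m^4).$$
On the other hand, $|\nabla u|^2=1+P$ and $u-\hat y\to0$ uniformly. By (19) and the choice of $y_1$, the left side is at least $c_2m^4-o(m^4)$ for some $c_2>0$. This is a contradiction. Therefore $m_0=0$ for all sufficiently small $\varepsilon$.

**The orbifold structure.** Return to a fixed limit space satisfying the hypotheses with such an $\varepsilon$. Since $m_0=0$, §§3–4 apply with every $m>0$, with uniform constants.

Let $m\to0$. The background metrics subconverge smoothly on $\Omega$ to an invariant metric $g_\infty$. The tensors $k$ tend to zero off the axis, and $Z\to0$. So $g_\infty$ is Einstein.

The charts of Lemma 3 are uniformly bi-Lipschitz, and the width of the core tends to zero. They subconverge to a homeomorphism $\Omega/\Gamma\to\mathcal W$ that is a local isometry for $g_\infty$ off the axis. Since $X$ is the completion of its regular set, it is a local isometry everywhere.

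Thus $\mathcal W$ is the smooth Einstein orbifold $(\Omega,g_\infty)/\Gamma$. Its singular set is the axis, which is a geodesic of length $(1+o(1))L$ from $p_0$ to $p_1$. Finally, $\mathcal W$ contains $B_{cD(z)}(z)$ for every $z$ on the axis. This proves Theorem B, and with it Theorem A. ∎
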